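\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\sc Proof: }}
\newcommand{\qed}{{\sc Q.e.d.}\medskip}
\newcommand{\grf}{\pi_1(S)}
\newcommand{\gln}{GL(n,\mathbb C)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{Simple Curves, Displacement and Finite Monodromy\\ for Surface Groups of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g$ with $r\geq 0$ punctures, and let $\rho$ be a representation of $\grf$ in $\gln$. By a {\em simple curve} we always mean an element of $\grf$ freely homotopic to an embedded {\em nonseparating} loop. Up to normalisation, the displacement in the symmetric space of a matrix with eigenvalues $\lambda_i$ is $(\sum_i\log^2|\lambda_i|)^{1/2}$. This article is about three kinds of representations which look small along simple curves.
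\begin{itemize}
\item {\sc Totally elliptic representations.} Here every simple curve has zero displacement. Unitary representations are the obvious examples. On punctured spheres, Deroin and Tholozan \cite{DT} found non unitary representations in $PSL(2,\mathbb R)$ for which no embedded loop is hyperbolic. See Maret \cite{Ma} for a classification in rank two.
\item {\sc Representations with a bounded orbit.} Here the orbit of $\rho$ under the Mapping Class Group is relatively compact in the character variety. Biswas, Gupta, Mj and Whang \cite{BGMW} classified these for $SL(2,\mathbb C)$ in positive genus. In higher rank, Landesman and Litt \cite{LL1} settled the case of {\em finite} orbits when $g\geq n^2$.
\item {\sc Representations with finite monodromy along simple curves.} Here every simple curve is sent to a matrix of finite order. By a theorem of Shankar \cite{Sh}, such representations arise from the Grothendieck--Katz $p$-curvature conjecture on generic curves. Patel, Shankar and Whang \cite{PSW} showed that the semisimple ones in $SL(2,\mathbb C)$ have finite image, and so proved the conjecture for generic curves in rank two. On the other hand, Koberda and Santharoubane \cite{KS} gave examples of large rank with infinite image.
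\end{itemize}
These works leave open the case of rank $n\geq 3$, in which simple curves are no longer known to control all traces. We determine the semisimple representations of all three kinds, in every rank, as soon as $g\geq 4n^2$. The main result is the following.

\begin{theorem}\label{main}
Assume $g\geq 4n^2$. For a semisimple representation $\rho$ of $\grf$ in $\gln$, the following are equivalent:
\begin{enumerate}
\item the trace of $\rho$ is bounded on simple curves,
\item the displacement of $\rho$ is bounded on simple curves,
\item $\rho$ is totally elliptic,
\item $\rho$ has a bounded orbit,
\item $\rho$ is conjugate to a unitary representation.
\end{enumerate}
\end{theorem}

In other words, either $\rho$ fixes a point of the symmetric space, or there are simple curves of arbitrarily large displacement.

We use the energy functional studied in Labourie's article \cite{La}. There, a {\em lower} bound for the displacement controls both the action of the Mapping Class Group and the energy functional on Teichm\"uller space, and produces a minimum of the energy (see also Goldman and Wentworth \cite{GW}). Here we start from an {\em upper} bound. It confines the orbit of $\rho$ under the mapping classes of a large subsurface. This produces a maximum of the energy, and in large genus a maximum is possible only if the energy vanishes.

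We now describe the other results.

\subsubsection*{Simple curves determine the character}

The first step of the proof is algebraic. In large genus, simple curves in a small subsurface span the algebra generated by $\rho$ (Proposition \ref{blocks}). This has the following consequence.

\begin{theorem}\label{traces}
Assume $g\geq 4n^2$. Two representations of $\grf$ in $\gln$ with the same traces on simple curves have the same character.
\end{theorem}

For Hitchin representations this rigidity is due to Bridgeman, Canary and Labourie \cite{BCL}, who use positivity and only need $g\geq 3$. Theorem \ref{traces} assumes nothing about the representations.

\subsubsection*{Finite monodromy is detected by simple curves}

Combining Theorem \ref{traces} with the theorem of Landesman and Litt, we obtain

\begin{theorem}\label{finite}
Assume $g\geq 4n^2$. A semisimple representation of $\grf$ in $\gln$ which sends every simple curve to a matrix of finite order has finite image.
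\end{theorem}

\subsubsection*{The $p$-curvature conjecture holds on generic curves of large genus}

The conjecture of Grothendieck and Katz \cite{Ka} predicts that an algebraic flat connection has finite monodromy if its reduction modulo $p$ has zero $p$-curvature for almost all primes $p$. By the {\em generic curve} of genus $g$ we mean the smooth projective curve given by the geometric generic point of the moduli space of curves over $\mathbb Q$.

\begin{coro}\label{pcurv}
The $p$-curvature conjecture holds for connections of rank $n$ on the generic curve of genus $g\geq 4n^2$.
\end{coro}

To our knowledge, the conjecture was known on generic curves only in rank at most two \cite{PSW}, apart from special classes of connections such as Gauss--Manin and solvable ones.

\subsubsection*{Comments}

By \cite{KS}, Theorem \ref{finite} needs some lower bound on $g$ in terms of $n$. We do not claim that $4n^2$ is optimal. Unipotent representations show that semisimplicity is needed in Theorem \ref{main}.

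Several ingredients are borrowed. For closed surfaces, the plurisubharmonicity of the energy is a theorem of Toledo \cite{To}, and the kernel of the Levi form was described in terms of Higgs bundles by To\v{s}i\'c \cite{Ts}. We need a version with a puncture, which we prove directly. The count of sections in Proposition \ref{nomax} is modelled on the global generation arguments of Landesman and Litt \cite{LL2}. The use of a redundant handle in Section \ref{secalg} is in the spirit of \cite{DuT} and \cite{AG}.

\subsubsection*{Outline of the paper}
\begin{itemize}
\item{\sc 2. Simple curves and algebras.} We construct spanning blocks of handles and prove Theorem \ref{traces}.
\item{\sc 3. Energy on a punctured surface.} We bound the second variation of the energy from below.
\item{\sc 4. Bounded orbits.} We show that in large genus an irreducible representation of a once punctured surface group with a relatively compact orbit is unitary.
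\item{\sc 5. Displacement of simple curves.} We prove Theorem \ref{main}.
\item{\sc 6. Finite monodromy.} We prove Theorem \ref{finite} and Corollary \ref{pcurv}.
\end{itemize}

\section{Simple curves and algebras}\label{secalg}

\subsection{Markings}

We write $[a,b]=aba^{-1}b^{-1}$. A {\em marking} is a system of generators
$$
(a_1,b_1),\ldots,(a_g,b_g),c_1,\ldots,c_r,\qquad [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_r=1,
$$
of $\grf$ which is the image of the standard system under a homeomorphism of $S$ fixing the base point. Its {\em terms} are the {\em handles} $(a_i,b_i)$ and the {\em punctures} $c_j$. For $I=\{i_1<\cdots<i_k\}$ we put $a_I=a_{i_1}\cdots a_{i_k}$, with $a_\emptyset=1$.

\begin{lemma}\label{simple}
For every marking and every nonempty $I$, the element $a_I$ is a simple curve.
\end{lemma}

\proof Put $a_i'=b_ia_i^{-1}b_i^{-1}$. Cutting $S$ along the curves $a_i$ gives a planar surface with standard generators $a_1,a_1',\ldots,a_g,a_g',c_1,\ldots,c_r$. In a planar surface, a product of distinct standard generators taken in increasing order is represented by an embedded loop. Finally $a_I$ is nonzero in the homology of the closed up surface, so this loop does not separate. \qed

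If $X$ is a term, $[X]$ denotes its commutator when $X$ is a handle, and $X$ itself when $X$ is a puncture. We write $X^u$ for $uXu^{-1}$. We use three moves.
\begin{itemize}
\item {\em Twist.} Replace a handle $(a,b)$ by $(ab,b)$.
\item {\em Exchange.} Replace two consecutive handles, or two consecutive punctures, $X,Y$ by $Y^{[X]},X$ or by $Y,X^{[Y]^{-1}}$.
\item {\em Slide.} Let $(a,b)$ be a handle followed by a handle $(x,y)$ or by a puncture $x$, and put $a'=ba^{-1}b^{-1}$. Keep $a$, and replace
$$
b\mapsto a'xb,\qquad x\mapsto a'xa'^{-1},\qquad y\mapsto y(a'x)^{-1}.
$$
This is the Dehn twist along $a'x$.
\end{itemize}
Each move is an automorphism of the free group on the generators which fixes the relator and permutes the conjugacy classes of the punctures. By the Dehn--Nielsen--Baer Theorem \cite{FM}, it transforms markings into markings.

\subsection{Spanning blocks}

Let $\cA$ be a complex algebra of dimension $d$, and let $\rho:\grf\to\cA^\times$ be a homomorphism whose image spans $\cA$. All algebras and subalgebras are unital. By finite dimensionality, a subalgebra which contains an invertible element of $\cA$ contains its inverse. We say that a term lies in a subalgebra, or that some terms generate a subalgebra, when their images under $\rho$ do.

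A set of consecutive handles, with set of indices $P$, is a {\em spanning block} if the elements $\rho(a_I)$, $I\subset P$, span the vector space $\cA$.

\begin{proposition}\label{blocks}
If $g\geq(\ell+1)d$, there is a marking which begins with $\ell$ disjoint spanning blocks, each made of fewer than $d$ handles.
\end{proposition}

We add handles one at a time, using the following lemma.

\begin{lemma}\label{step}
Consider a marking in which the terms after the $k$-th handle generate $\cA$, and assume $g-k\geq d$. Let $\cB$ be a proper subalgebra of $\cA$. Then there is a marking with the same first $k$ handles, such that $\rho(a_{k+1})\notin\cB$ and the terms after the $(k+1)$-th handle generate $\cA$.
\end{lemma}

\proof We ignore the first $k$ handles and only move the other terms. Moves do not change the group which these terms generate. Call a term {\em inner} if it lies in $\cB$, and {\em outer} otherwise. Conjugation by an invertible element of $\cB$ preserves both types. By exchanges in which the outer term is the one being conjugated, we arrange that inner handles precede outer handles, and that outer punctures precede inner punctures.

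The algebras generated by the first $0,1,\ldots,g-k$ handles form an increasing chain starting from $\mathbb C$. It has at most $d-1$ strict inclusions. Hence some handle $T$ lies in the algebra generated by the handles which precede it.

Suppose first that $T$ is outer. Bring it to the front by exchanges $X,T\mapsto T,X^{[T]^{-1}}$. The handles which preceded $T$ are all conjugated by one element of the algebra they generate. So they still generate that algebra, which contains $T$. Thus the terms after $T$ generate $\cA$.

Suppose now that $T$ is inner. Let $\mathcal D\subset\cB$ be the algebra generated by the other inner handles. It contains $T$. Move $T$ behind these handles by exchanges $T,Y\mapsto Y,T^{[Y]^{-1}}$. It becomes a handle $(a,b)$ which still lies in $\mathcal D$. Since $\cB\neq\cA$ there is an outer term, and by our ordering the term following $(a,b)$ is outer. It is a puncture $x$ or a handle $(x,y)$, and after a twist we may assume $\rho(x)\notin\cB$.

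Now slide. The new handle $T'=(a,a'xb)$ is outer. The algebra generated by all the other terms contains $\mathcal D$, hence $a$, $b$ and $a'$, hence $x$, and then $y$ in the case of a handle. So it is $\cA$. Bring $T'$ to the front by exchanges $X,T'\mapsto (T')^{[X]},X$. It only passes inner handles, so it remains outer, and the other terms do not change.

In both cases the first handle is outer and the following terms generate $\cA$. After a twist if necessary, the first letter of this handle is not in $\cB$. \qed

\subsubsection{Proof of Proposition \ref{blocks}}

We fix the handles one after another, so that the terms which are not yet fixed always generate $\cA$. Suppose that $k$ handles are fixed, and that the block under construction has indices $k_0+1,\ldots,k$. Let $L$ be the span of the $\rho(a_I)$ for $I\subset\{k_0+1,\ldots,k\}$. It contains $1$.

If $L=\cA$, the block is complete and we start the next one. Otherwise
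$$
\cB=\{z\in\cA\ :\ Lz\subset L\}
$$
is a proper subalgebra, and we apply Lemma \ref{step}. The new span $L+L\rho(a_{k+1})$ is strictly larger than $L$. So each block uses at most $d-1$ handles. Throughout the process we have $g-k\geq g-\ell(d-1)\geq d$, as the lemma requires. \qed

\subsubsection{Proof of Theorem \ref{traces}}

Let $\rho_1$ and $\rho_2$ be the two representations. Let $\cA\subset M_n(\mathbb C)\times M_n(\mathbb C)$ be the span of the image of $(\rho_1,\rho_2)$. Its dimension $d$ is at most $2n^2$, so $g\geq 2d$. By Proposition \ref{blocks} and Lemma \ref{simple}, $\cA$ is spanned by $1$ and the images of simple curves. The linear form $(z_1,z_2)\mapsto\tr z_1-\tr z_2$ vanishes on these elements, hence on $\cA$. \qed

\section{Energy on a punctured surface}\label{secenergy}

In this section and the next, $\Sigma$ is a closed oriented surface of genus $h\geq 2$, $x_0$ is a point of $\Sigma$, and $\Sigma^*=\Sigma\setminus\{x_0\}$. The group $F=\pi_1(\Sigma^*)$ is free on $a_1,b_1,\ldots,a_h,b_h$, and $c=\prod_i[a_i,b_i]$ goes around $x_0$. Let $\mathcal T$ be the Teichm\"uller space of $(\Sigma,x_0)$.

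We call a representation $\rho$ of $F$ in $\gln$ {\em admissible} if $\rho(c)$ is conjugate to a unitary matrix and the determinant of each composition factor of $\rho$ has modulus one. The composition factors are then admissible too.

\subsection{Energy}

Let $(V,\nabla)$ be the flat bundle of an admissible representation $\rho$. A locally Lipschitz Hermitian metric $H$ on $V$ gives a decomposition $\nabla=D+\Psi$, where $D$ is unitary and $\Psi$ is self-adjoint. Given a complex structure $J$ on $\Sigma$, let $\varphi$ be the $(1,0)$-part of $\Psi$. In a holomorphic coordinate $z=x+iy$ we write $\varphi=A\,dz$. We put $\langle A,B\rangle=\tr(AB^*)$ and
$$
E(J,H)=\Vert A\Vert^2=\int_{\Sigma^*}|A|^2\,dx\,dy,\qquad e_\rho(J)=\inf_H E(J,H).
$$
From now on we omit $dx\,dy$, and $\Vert\cdot\Vert$ is the $L^2$ norm. The function $e_\rho$ on $\mathcal T$ is the {\em energy functional}. It is finite, since there are metrics which are parallel near $x_0$.

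If $J_\nu$ has Beltrami coefficient $\nu$ with respect to $J$, then
\begin{equation}\label{beltrami}
E(J_\nu,H)=\int\frac{(1+|\nu|^2)|A|^2-2\re(\nu\tr A^2)}{1-|\nu|^2}.
\end{equation}
In particular $E(J_\nu,H)=(1+O(\sup|\nu|))E(J,H)$, uniformly in $H$ and $\rho$. So $e_\rho$ is continuous.

\begin{lemma}\label{soft}
\begin{enumerate}
\item The function $e_\rho$ is the sum of the energy functionals of the composition factors of $\rho$.
\item If $\rho$ ranges over admissible representations with a given value of $\rho(c)$, then $e_\rho(J)$ is upper semicontinuous in $(\rho,J)$.
\end{enumerate}
\end{lemma}

\proof A metric on $V$ splits a composition series orthogonally. The diagonal blocks of $\Psi$ are then the forms attached to the induced metrics on the factors. So $e_\rho$ is at least the sum.

Conversely, $\rho(c)$ is diagonalisable, so the series has a smooth splitting which is flat near $x_0$. The off-diagonal part of $\nabla$ is then strictly upper triangular, with compact support. Take metrics $H_i$ on the factors and give $V$ the metric $\bigoplus_i N^iH_i$. As $N\to\infty$, its energy tends to $\sum_iE(J,H_i)$. This proves (1).

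Cover $\Sigma^*$ by a punctured disc and finitely many discs, with simply connected overlaps. The bundle of $\rho$ is obtained from a fixed flat bundle on the punctured disc and trivial bundles on the discs, by flat gluing maps which depend continuously on $\rho$. A partition of unity identifies the bundle of a nearby representation with $V$, so that the connection becomes $\nabla+\beta$, with $\beta$ uniformly small and supported in a fixed compact set. Hence the energy of a fixed metric of finite energy is continuous in $(\rho,J)$. This gives (2). \qed

\subsection{Harmonic metrics}

For the rest of this section $\rho$ is admissible and irreducible, and $J$ is fixed. The group $\rho(F)$ acts on $SL(n,\mathbb C)/SU(n)$ without fixed point at infinity, and there is an equivariant map of finite energy. Hence there is a harmonic one of finite energy (Corlette \cite{Co}). That is, $V$ carries a smooth metric $H$ of finite energy, with parallel determinant, such that
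\begin{equation}\label{hitchin}
D_{\bar z}A=0,\qquad [D_z,D_{\bar z}]=-[A,A^*].
\end{equation}
From now on $D$, $\varphi$, $A$ and all norms refer to this metric.

For a traceless section $\xi$ of ${\rm End}\,V$, put
$$
q(\xi)=\tfrac12\big(|D_z\xi|^2+|D_{\bar z}\xi|^2+|[A,\xi]|^2+|[A^*,\xi]|^2\big),\qquad Q(\xi)=\int q(\xi).
$$
If $s$ is self-adjoint, then $q(s)=|D_zs|^2+|[A,s]|^2$. If $s_1$ and $s_2$ are self-adjoint, then $q(s_1-is_2)=q(s_1)+q(s_2)$. If $\xi$ has compact support, integration by parts and (\ref{hitchin}) give
\begin{equation}\label{kahler}
Q(\xi)=\Vert D_{\bar z}\xi\Vert^2+\Vert[A,\xi]\Vert^2.
\end{equation}

Let $\Sigma_0$ be the complement of a small open disc around $x_0$. If $q(\xi)$ vanishes on $\Sigma_0$, then $\xi$ is $\nabla$-parallel there, hence zero by Schur's Lemma. By Rellich's Theorem we deduce that
\begin{equation}\label{poincare}
\Vert\xi\Vert^2_{W^{1,2}(\Sigma_0)}\leq C(\Sigma_0)\,Q(\xi).
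\end{equation}

\subsubsection{Comparison with other metrics}

Multiplying a metric by a function so as to give it the same determinant as $H$ removes the trace of $\Psi$, and does not increase the energy. So it is enough to consider the metrics $H_s=H(e^{s}\cdot,e^s\cdot)$, with $s$ self-adjoint and traceless.

Put $\theta=\ad s$. This is a self-adjoint operator of norm at most $2|s|$. The map $e^s$ is an isometry from $H_s$ to $H$, and the self-adjoint part of $e^s\nabla e^{-s}$ is $A_s\,dz+A_s^*\,d\bar z$, where
$$
A_s=\cosh(\theta)A-\frac{\sinh\theta}{\theta}D_zs.
$$
Thus $E(J_\nu,H_s)$ is given by (\ref{beltrami}) with $A_s$ in place of $A$. We define
$$
R(s)=|A_s|^2-|A|^2+2\re\langle A,D_zs\rangle .
$$

\begin{lemma}\label{pointwise}
We have $R(s)\geq\frac12|A_s-A|^2$. Moreover, let $\delta>0$ and $\bar s=\kappa s$, where $\kappa=\min(1,\delta/|s|)$. Then $R(s)\geq e^{-4\delta}q(\bar s)$.
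\end{lemma}

\proof Put $\alpha=\frac12(D_zs-\theta A)$ and $\beta=\frac12(D_zs+\theta A)$. For real $\tau$,
$$
\frac{d}{d\tau}A_{\tau s}=-e^{\tau\theta}\alpha-e^{-\tau\theta}\beta,\qquad
\frac{d^2}{d\tau^2}|A_{\tau s}|^2=4|e^{\tau\theta}\alpha|^2+4|e^{-\tau\theta}\beta|^2 .
$$
By Taylor's formula,
$$
R(s)=4\int_0^1(1-\tau)\big(|e^{\tau\theta}\alpha|^2+|e^{-\tau\theta}\beta|^2\big)d\tau.
$$
For every real $\lambda$, the inequality $e^\lambda\geq 1+\lambda$ gives
$$
4\int_0^1(1-\tau)e^{2\lambda\tau}d\tau=\frac{e^{2\lambda}-1-2\lambda}{\lambda^2}\geq\Big(\int_0^1e^{\lambda\tau}d\tau\Big)^2.
$$
Diagonalising $\theta$, we get
$$
R(s)\geq\Big|\int_0^1e^{\tau\theta}\alpha\,d\tau\Big|^2+\Big|\int_0^1e^{-\tau\theta}\beta\,d\tau\Big|^2\geq\frac12|A_s-A|^2.
$$
For $\tau\leq\kappa$, the norm of $\tau\theta$ is at most $2\delta$. Therefore
$$
R(s)\geq 4e^{-4\delta}(|\alpha|^2+|\beta|^2)\int_0^\kappa(\kappa-\tau)d\tau=e^{-4\delta}\kappa^2q(s).
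$$
Finally $\bar s$ is the radial projection of $s$ to a ball, so $q(\bar s)\leq\kappa^2q(s)$. \qed

\begin{lemma}\label{compact}
For every $\nu$, $e_\rho(J_\nu)$ is the infimum of $E(J_\nu,H_s)$ over Lipschitz sections $s$ with compact support in $\Sigma^*$. For such a section, $\Vert A_s\Vert^2=\Vert A\Vert^2+\int R(s)$. In particular $e_\rho(J)=\Vert A\Vert^2$.
\end{lemma}

\proof Let $s$ be such that $A_s$ is in $L^2$, and let $\chi$ be a locally Lipschitz function with values in $[0,1]$. Since $\theta s=0$, we have
$$
A_{\chi s}=A_{\tau s}\big|_{\tau=\chi}-(\partial_z\chi)s.
$$
The function $|A_{\tau s}|^2$ is convex in $\tau$, so the first term is bounded by $|A|+|A_s|$. Pairing $A_s-A$ with $s$ shows that $\big|\partial_z|s|\big|\leq|A|+|A_s|$.

Take first $\chi=\min(1,N/|s|)$. By dominated convergence, $A_{\chi s}\to A_s$ in $L^2$ as $N\to\infty$. So we may assume that $s$ is bounded. Next take logarithmic cutoff functions $\chi$, which vanish near $x_0$, tend to $1$ pointwise and satisfy $\Vert\partial_z\chi\Vert\to0$. Again $A_{\chi s}\to A_s$ in $L^2$. This proves the first assertion.

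If $s$ has compact support, then $\int\langle A,D_zs\rangle=0$ by (\ref{hitchin}). The other assertions follow, since $R(s)\geq0$. \qed

\subsection{The energy is plurisubharmonic}

For a smooth Beltrami differential $\mu$ with compact support in $\Sigma^*$, we define
$$
\Lambda_\rho(\mu)=\inf_\xi\Big(\Vert D_{\bar z}\xi-\mu A\Vert^2+\Vert[A,\xi]\Vert^2\Big),
$$
where $\xi$ ranges over traceless Lipschitz sections of ${\rm End}\,V$ with compact support.

\begin{proposition}\label{second}
Let $\mu_t=t\mu+O(t^2)$ be a holomorphic family of smooth Beltrami differentials, supported in a fixed compact subset of $\Sigma^*$. Put $J_t=J_{\mu_t}$. Then, as $\varepsilon\to0$,
$$
\frac1{2\pi}\int_0^{2\pi}e_\rho(J_{\varepsilon e^{i\omega}})\,d\omega\ \geq\ e_\rho(J)+2\Lambda_\rho(\mu)\,\varepsilon^2-O(\varepsilon^{5/2}).
$$
\end{proposition}

\proof Choose $\Sigma_0$ containing the supports of the $\mu_t$. By Lemma \ref{compact}, to compute $e_\rho(J_t)$ we only need the compactly supported $s$ such that $E(J_t,H_s)\leq E(J_t,H)$. All the estimates below are uniform in such $s$.

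Put $B=A_s-A$. By (\ref{beltrami}) and Lemma \ref{compact},
\begin{equation}\label{diff}
E(J_t,H_s)-E(J_t,H)=\int R(s)-4\re\int t\mu\tr(AB)+O\big(|t|\Vert B\Vert^2+|t|^2\Vert B\Vert\big).
\end{equation}
The left hand side is nonpositive and $\int R(s)\geq\frac12\Vert B\Vert^2$. Hence, for $t$ small,
$$
\Vert B\Vert=O(|t|),\qquad \int R(s)=O(|t|^2).
$$

We truncate $s$ at height $\delta=|t|^{1/2}$. By Lemma \ref{pointwise},
$$
Q(\bar s)=O(|t|^2),\qquad \int R(s)\geq Q(\bar s)-O(|t|^{5/2}).
$$
By (\ref{poincare}), the subset $\Omega$ of $\Sigma_0$ where $|s|>\delta$ has area $O(|t|^2/\delta^2)=O(|t|)$. By Cauchy--Schwarz, the $L^1$ norm of $B+D_z\bar s$ on $\Omega$ is $O(|t|^{3/2})$. On $\Sigma_0\setminus\Omega$ we have $s=\bar s$, and almost everywhere
$$
|B+D_z\bar s|=\Big|\frac{\cosh\theta-1}{\theta}\,\theta A-\Big(\frac{\sinh\theta}{\theta}-1\Big)D_zs\Big|\leq C\delta\,q(\bar s)^{1/2}.
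$$
So the $L^1$ norm of $B+D_z\bar s$ on all of $\Sigma_0$ is $O(|t|^{3/2})$. Since $\tr(AD_z\bar s)=\langle A,D_{\bar z}\bar s\rangle$, Equation (\ref{diff}) yields
$$
E(J_t,H_s)\geq E(J_t,H)+Q(\bar s)+4\re\int\langle t\mu A,D_{\bar z}\bar s\rangle-O(|t|^{5/2}).
$$
Expanding $E(J_t,H)$ by (\ref{beltrami}), we obtain
\begin{equation}\label{lower}
e_\rho(J_t)\geq e_\rho(J)-2\re\int\mu_t\tr A^2+m(t)-O(|t|^{5/2}),
\end{equation}
where
$$
m(t)=2|t|^2\Vert\mu A\Vert^2+\inf_v\Big(Q(v)+4\re\int\langle t\mu A,D_{\bar z}v\rangle\Big),
$$
and $v$ ranges over self-adjoint traceless Lipschitz sections with compact support.

The second term on the right of (\ref{lower}) is harmonic in $t$ and vanishes at $0$, so its mean on circles is zero. The infimum in $m(t)$ is minus the squared $Q$-norm of a bounded linear form which depends $\mathbb R$-linearly on $t$. So $m$ is a real quadratic form, and its mean on the circle $|t|=\varepsilon$ is $\frac12(m(1)+m(i))\varepsilon^2$. Writing $\xi=v_1-iv_2$ and using (\ref{kahler}), we find
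\begin{eqnarray*}
m(1)+m(i)&=&\inf_\xi\Big(Q(\xi)+4\re\int\langle\mu A,D_{\bar z}\xi\rangle+4\Vert\mu A\Vert^2\Big)\\
&=&\inf_\xi\Big(\Vert D_{\bar z}\xi+2\mu A\Vert^2+\Vert[A,\xi]\Vert^2\Big)\ =\ 4\Lambda_\rho(\mu).
\end{eqnarray*}
\qed

\begin{coro}\label{psh}
The energy functional of every admissible representation is plurisubharmonic on $\mathcal T$.
\end{coro}

\proof By Lemma \ref{soft} we may assume that $\rho$ is irreducible. The tangent space of $\mathcal T$ is $H^1(\Sigma,T_\Sigma(-x_0))$, and every class has a Dolbeault representative which vanishes near $x_0$. So linear families of smooth Beltrami differentials with compact support in $\Sigma^*$ give holomorphic charts of $\mathcal T$.

Proposition \ref{second} applies at every point of a complex line in such a chart. Hence, for $\eta>0$, the continuous function $e_\rho+\eta|t|^2$ on this line is at each point strictly smaller than its means on small circles. It is therefore subharmonic. We let $\eta$ tend to $0$. \qed

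\section{Bounded orbits}

Let $\Gamma$ be the group of automorphisms of $F$ which fix $c$. It is the Mapping Class Group of $\Sigma$ minus an open disc, and it maps onto the Mapping Class Group of $(\Sigma,x_0)$ \cite{FM}. The aim of this section is the following result.

\begin{theorem}\label{bounded}
Assume $h\geq3$ and $h>n^2$. Let $\rho$ be an irreducible representation of $F$ in $\gln$ whose $\Gamma$-orbit is relatively compact in ${\rm Hom}(F,\gln)$. Then $\rho$ preserves a positive definite Hermitian form.
\end{theorem}

\subsection{The Levi form does not vanish in large genus}

\begin{proposition}\label{nomax}
Let $\rho$ be irreducible and admissible, of rank $n$ with $n^2<h$. Let $J$ be a complex structure at which $\Lambda_\rho(\mu)=0$ for all $\mu$. Then $e_\rho(J)=0$.
\end{proposition}

We need the following part of Simpson's theory \cite{Si}. A harmonic bundle on $\Sigma^*$ is {\em tame} if the eigenvalues of its Higgs field are $O(|dz|/|z|)$, where $z$ is a coordinate centred at $x_0$.

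\begin{theorem}\label{simpson}{\sc [Simpson]}
The Higgs field of a tame harmonic bundle has norm $O(|dz|/|z|)$. The holomorphic sections of norm $O(|z|^{-\eta})$ for all $\eta>0$ define an extension of the bundle to a holomorphic vector bundle on $\Sigma$. Every subbundle of this extension which is invariant under the Higgs field has degree at most $0$.
\end{theorem}

The last assertion is usually stated for the parabolic degree. For this extension the weights lie in $[0,1)$, so the degree is at most the parabolic degree.

\medskip
\noindent{\sc Proof of Proposition \ref{nomax}: } By Lemma \ref{compact} we must show that $\varphi=0$. Assume that it is not.

Near $x_0$, the functions $|\tr A^j|^{2/j}$ are subharmonic and integrable. By the mean value inequality they are $O(|z|^{-2})$. So $V$ and ${\rm End}\,V$ are tame. Let $\mathcal E$ be the extension of ${\rm End}\,V$ given by Theorem \ref{simpson}, and let $\cZ\subset\mathcal E$ be the kernel of the Higgs field $\ad\varphi$. Then $\cZ$ is a subbundle of rank at most $n^2$, and
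\begin{equation}\label{negative}
\hbox{every subsheaf of $\cZ$ has degree at most $0$.}
\end{equation}
Since $zA$ is bounded and commutes with $A$, we may regard $\varphi$ as a nonzero morphism from $T_\Sigma(-x_0)$ to $\cZ$.

We claim that this morphism induces zero on $H^1$. Let $\mu$ be a smooth Beltrami differential with compact support in $\Sigma^*$. By hypothesis there are compactly supported $\xi_j$ such that $D_{\bar z}\xi_j\to\mu A$ and $[A,\xi_j]\to0$ in $L^2$. By (\ref{kahler}), $Q(\xi_j)$ is bounded. By (\ref{poincare}), a subsequence converges weakly in $W^{1,2}_{loc}(\Sigma^*)$ to a section $\xi$ with
$$
D_{\bar z}\xi=\mu A,\qquad[A,\xi]=0,\qquad Q(\xi)<\infty.
$$
By ellipticity $\xi$ is smooth, and it takes values in $\cZ$.

Near $x_0$ the section $\xi$ is holomorphic, and by (\ref{hitchin})
$$
\partial_z\partial_{\bar z}|\xi|^2=|D_z\xi|^2+|[A^*,\xi]|^2\geq0.
$$
The function $|\xi|$ has finite Dirichlet integral, so it is in $L^k$ near $x_0$ for every finite $k$. The mean value inequality on the disc of centre $z$ and radius $|z|/2$ then gives $|\xi(z)|=O(|z|^{-2/k})$. Thus $\xi$ extends to a smooth section of $\cZ$ over $\Sigma$, with $\bar\partial\xi=\mu\varphi$. This proves the claim.

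Let $\mathcal N\subset\cZ$ be the line subbundle containing the image of $\varphi$. The morphism $T_\Sigma(-x_0)\to\mathcal N$ has torsion cokernel, so it is onto on $H^1$. Hence $H^1(\mathcal N)\to H^1(\cZ)$ is zero, and $H^0(\cZ/\mathcal N)\to H^1(\mathcal N)$ is onto. By Riemann--Roch,
$$
\dim H^0(\cZ/\mathcal N)\geq h-1-\deg\mathcal N.
$$
Let $\mathcal G$ be the subsheaf of $\cZ/\mathcal N$ generated by its global sections, and let $l\leq n^2-1$ be its rank. Applying (\ref{negative}) to the preimage of $\mathcal G$ in $\cZ$ gives $\deg\mathcal G\leq-\deg\mathcal N$. Choose $l$ generically independent sections of $\mathcal G$. They define a trivial subsheaf whose quotient is a torsion sheaf of length $\deg\mathcal G$. Therefore
$$
\dim H^0(\cZ/\mathcal N)=\dim H^0(\mathcal G)\leq l+\deg\mathcal G\leq n^2-1-\deg\mathcal N.
$$
We obtain $h\leq n^2$, a contradiction. \qed

\subsection{The energy has a maximum}

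We first record two standard facts.

\begin{lemma}\label{det}
Let $\lambda:F\to\mathbb C^*$ be a homomorphism such that $|\lambda|$ is bounded above on the $\Gamma$-orbit of $a_1$. Then $|\lambda|=1$.
\end{lemma}

\proof The group $\Gamma$ acts on $H_1(F,\mathbb Z)$ through $Sp(2h,\mathbb Z)$, hence transitively on primitive vectors. The linear form $\log|\lambda|$ is bounded above on these vectors, so it vanishes. \qed

\begin{lemma}\label{constant}
If $h\geq3$, every $\Gamma$-invariant plurisubharmonic function on $\mathcal T$ is constant.
\end{lemma}

\proof The Satake compactification of the moduli space $\mathcal M_h$ is projective, and its boundary has codimension at least two. So any two points of $\mathcal M_h$ lie on a connected compact curve \cite{HM}. The forgetful map $\mathcal T/\Gamma\to\mathcal M_h$ is proper with connected fibres. So any two points of $\mathcal T/\Gamma$ lie on a connected compact analytic subset. The function attains its maximum on this subset, and by the maximum principle it is constant there. \qed

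\subsubsection{Proof of Theorem \ref{bounded}}

Let $\mathcal K$ be the closure of the orbit of $\rho$. It is compact and $\Gamma$-invariant, and all its elements take the value $\rho(c)$ on $c$.

We first check that they are admissible. Conjugation by $c$ belongs to $\Gamma$, and $\rho(F)$ spans $M_n(\mathbb C)$. So the operators of conjugation by $\rho(c)^k$, $k\in\mathbb Z$, are uniformly bounded on $M_n(\mathbb C)$. Since $\det\rho(c)=1$, the matrices $\rho(c)^k$ are bounded, and $\rho(c)$ is conjugate to a unitary matrix. For $\sigma$ in $\mathcal K$, the eigenvalues of $\sigma$ are bounded on the orbit of $a_1$. By Lemma \ref{det}, the determinants of its composition factors have modulus one.

We now define
$$
u(J)=\max_{\sigma\in\mathcal K}e_\sigma(J).
$$
By Lemma \ref{soft} the maximum is attained and $u$ is upper semicontinuous. By Corollary \ref{psh}, $u$ is plurisubharmonic. It is $\Gamma$-invariant, hence constant by Lemma \ref{constant}.

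Fix $J$ and choose $\sigma$ in $\mathcal K$ with $e_\sigma(J)=u$. Then $e_\sigma$ has a maximum at $J$. Let $\sigma_i$ be the composition factors of $\sigma$. Adding the inequalities of Proposition \ref{second} for the $\sigma_i$, we get $\sum_i\Lambda_{\sigma_i}(\mu)\leq0$ for every $\mu$. So each $\Lambda_{\sigma_i}$ vanishes identically. By Proposition \ref{nomax},
$$
u=\sum_ie_{\sigma_i}(J)=0.
$$
It follows that $e_\rho(J)=0$. By Lemma \ref{compact}, the harmonic metric of $\rho$ has zero energy, that is, it is parallel. \qed

\section{Displacement of simple curves}

We prove Theorem \ref{main}. The implications $(5)\Rightarrow(3)\Rightarrow(2)\Rightarrow(1)$ and $(5)\Rightarrow(4)$ are clear. The Mapping Class Group acts transitively on free homotopy classes of simple curves, which gives $(4)\Rightarrow(1)$. It remains to prove $(1)\Rightarrow(5)$.

So let $\rho$ be semisimple, with bounded trace on simple curves. Let $\cA$ be the span of its image. This is a semisimple algebra of dimension $d\leq n^2$, and the bilinear form $\tr(z_1z_2)$ is nondegenerate on $\cA$. Let $\rho_0$ be an irreducible summand of $\rho$. We must show that $\rho_0$ preserves a positive definite Hermitian form. Note that $\rho_0$ is irreducible on every subgroup whose image generates $\cA$.

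\begin{lemma}\label{complement}
Suppose that a marking has a spanning block of fewer than $d$ handles, and that the handles outside this block generate $\cA$. Then the restriction of $\rho_0$ to the group generated by the handles outside the block preserves a positive definite Hermitian form.
\end{lemma}

\proof Bring the block to the front by exchanges $X,Y\mapsto Y^{[X]},X$. This conjugates the whole block by one element, so it still spans, and the other handles do not change. Let $1,\ldots,m$ be its indices.

Let $F$ be the free group on the remaining $h=g-m$ handles. We have $h>3n^2$. Let $\Gamma$ be the group of automorphisms of $F$ which fix the product of their commutators. For $\phi$ in $\Gamma$, replacing these handles by their images under $\phi$ gives a new marking, to which we may further apply a twist. By Lemma \ref{simple}, the elements
$$
a_I\,\phi(a_j),\qquad a_I\,\phi(a_jb_j),\qquad I\subset\{1,\ldots,m\},\quad j>m,
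$$
are simple curves. So their traces are bounded independently of $\phi$.

The $\rho(a_I)$ span $\cA$ and the trace form is nondegenerate. Hence the matrices $\rho(\phi(a_j))$ and $\rho(\phi(a_jb_j))$ are bounded. By Lemma \ref{det} their determinants have modulus one, so their inverses are bounded too. Thus the restriction of $\rho$ to $F$ has a relatively compact $\Gamma$-orbit, and so does that of $\rho_0$. The latter is irreducible, and Theorem \ref{bounded} applies. \qed

We can now conclude. Since $g\geq4d$, Proposition \ref{blocks} gives a marking which begins with three spanning blocks $P_1$, $P_2$, $P_3$. They do not contain the last handle.

By Lemma \ref{complement}, the handles outside $P_1$ preserve a positive definite form $H_1$, and the handles outside $P_2$ preserve a positive definite form $H_2$. Both forms are preserved by $P_3$, on which $\rho_0$ is irreducible. So they are proportional, and all the handles preserve $H_1$.

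Let finally $x$ be a puncture of the marking. By exchanges which only conjugate the other punctures, place $x$ just after the last handle $(a,b)$, and slide. The new marking has the same three blocks. So its handles also preserve a positive definite form, and this form is proportional to $H_1$ because of $P_3$. In particular $\rho_0(a'xb)$ preserves $H_1$, and hence so does $\rho_0(x)$. Thus the whole image of $\rho_0$ preserves $H_1$. \qed

\section{Finite monodromy}

\subsection{Proof of Theorem \ref{finite}}

We use the main theorem of \cite{LL1}, which holds for any number of punctures.

\begin{theorem}\label{ll}{\sc [Landesman--Litt]}
Let $\rho$ be a representation of $\grf$ in $\gln$ whose conjugacy class has a finite orbit under the Mapping Class Group. If $n<\sqrt{g+1}$, then $\rho$ has finite image.
\end{theorem}

Let $\rho$ be as in Theorem \ref{finite}. Its coefficients lie in a finitely generated field, and only finitely many roots of unity have degree at most $n$ over such a field. So the traces of $\rho$ on simple curves belong to a finite set $\Theta$. The same holds, with the same $\Theta$, for every representation in the orbit of $\rho$.

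On the affine variety of pairs of representations, consider the functions
$$
(\rho_1,\rho_2)\mapsto\tr\rho_1(\gamma)-\tr\rho_2(\gamma),
$$
where $\gamma$ is a simple curve. The ideal they generate is generated by finitely many of them, say those of $\gamma_1,\ldots,\gamma_N$. By Theorem \ref{traces}, a character is determined by its values on $\gamma_1,\ldots,\gamma_N$. Hence the orbit of $\rho$ contains at most $|\Theta|^N$ characters. A semisimple representation is determined up to conjugation by its character. So the orbit is finite, and Theorem \ref{ll} applies. \qed

\subsection{Proof of Corollary \ref{pcurv}}

Consider a connection of rank $n$ on the generic curve, with vanishing $p$-curvature for almost all $p$. Embed the field of definition in $\mathbb C$, and let $\rho$ be the monodromy. We use two known results about such a connection.
\begin{itemize}
\item {\sc [Shankar]} \cite{Sh} Every embedded loop has monodromy of finite order.
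\item {\sc [Chudnovsky, Andr\'e, Bost]} \cite{CC}, \cite{An}, \cite{Bo} If the identity component of the Zariski closure of the monodromy group is solvable, then the monodromy group is finite.
\end{itemize}
By the first result and Theorem \ref{finite}, the semisimplification of $\rho$ has finite image. So the image of $\rho$ is virtually unipotent. By the second result, it is finite. \qed

\end{document}
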